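\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[prop]{Remark}
\newtheorem{quest}[prop]{Question}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\bphi}{\mathbf{\Phi}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Stable embedded anisotropic minimal surfaces]{Stable embedded anisotropic minimal surfaces in $\mathbf{R}^{3}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that for an open and dense set of elliptic integrands, every properly embedded stable anisotropic minimal surface in $\RR^3$ is a plane. The integrand need not be close to area, and nothing is assumed about the area growth or the topology of the surface. We also prove the corresponding interior curvature estimate.

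The same method shows that a complete embedded minimal surface in $\RR^3$ that is $\delta$-stable for some $\delta>0$ is a plane. This answers a question of Meeks--P\'erez--Ros.
\end{abstract}

\section{Introduction}

Let $\cE$ be the set of smooth, positively $1$-homogeneous functions $\Phi:\RR^3\setminus\{0\}\to(0,\infty)$ that are \emph{elliptic}, meaning that $D^2\Phi(\nu)$ is positive definite on $\nu^\perp$ for all $\nu\in S^2$. We do not require $\Phi(-\nu)=\Phi(\nu)$. A surface $M$ with unit normal $\nu$ has anisotropic area
\[
\bphi(M)=\int_M\Phi(\nu)\,d\mu .
\]
It is \emph{$\bphi$-stationary} if the first variation of $\bphi$ vanishes for compactly supported variations, and \emph{$\bphi$-stable} if, in addition, the second variation is nonnegative.

Our starting point is the lowest-dimensional case of the first question posed by Chodosh--Li in \cite{CL:aniso}.

\begin{quest}\label{quest:bern}
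For which $\Phi\in\cE$ must a complete, two-sided, $\bphi$-stable surface in $\RR^3$ be a plane?
\end{quest}

For the area functional, flatness is the theorem of Fischer-Colbrie--Schoen, do Carmo--Peng and Pogorelov \cite{FCS,dCP,Pog}; its local form is Schoen's curvature estimate \cite{Schoen}. For other integrands, flatness is known when $\Phi$ is close to area in $C^2$ \cite{Lin,CM:param}, or when the surface has quadratic area growth \cite{White:genus}.

The role of the closeness assumption is easy to describe. A $\bphi$-stable surface is \emph{$\delta$-stable}, that is,
\begin{equation}\label{eq:delta}
\delta\int_M|A|^2\varphi^2\le\int_M|\nabla\varphi|^2\qquad\text{for all }\varphi\in C^1_c(M),
\end{equation}
where $1/\delta$ is the \emph{ellipticity ratio} of $\Phi$: the largest eigenvalue of $D^2\Phi(\nu)|_{\nu^\perp}$, $\nu\in S^2$, divided by the smallest. If $\delta>\frac18$, then \eqref{eq:delta} and the Gauss--Bonnet formula force flatness \cite{Kawai}. For small $\delta$ they do not, even for minimal surfaces: the universal cover of Scherk's doubly periodic surface is $\delta$-stable for some $\delta>0$ (see \cite{FCS,MPR:liouville}). This example is only immersed, which leads to a second question.

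\begin{quest}\label{quest:delta}
Is a complete embedded minimal surface in $\RR^3$ that satisfies \eqref{eq:delta} for some $\delta>0$ a plane?
\end{quest}

Question \ref{quest:delta} comes from the work of Meeks--P\'erez--Ros \cite{MPR:liouville}, who answered it affirmatively for surfaces of finite genus.

\subsection{Main results}

We show that for embedded surfaces and generic integrands, the size of the ellipticity ratio is irrelevant.

\begin{theo}\label{theo:global}
There is a set $\cG\subset\cE$, open in the $C^4(S^2)$ topology and dense in the $C^\infty(S^2)$ topology, with the following property. If $\Phi\in\cG$, then every connected, properly embedded, $\bphi$-stable surface in $\RR^3$ is a plane.
\end{theo}

The genericity condition is concrete. Call a surface \emph{reversible} if it is $\bphi$-stationary for both choices of unit normal. Call $\Phi$ \emph{irreversible} if every connected reversible surface, however small, lies in a plane. The set $\cG$ contains every irreversible integrand. A reversible surface solves two equations in one unknown, and in Appendix \ref{app:irr} we compute a compatibility condition $\cO_\Phi=0$ for this system. A real analytic $\Phi$ is irreversible as soon as $\cO_\Phi$ is nonzero at a single point.

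Theorem \ref{theo:global} follows from an interior estimate.

\begin{theo}\label{theo:local}
Let $\Phi\in\cG$, and let $M$ be a $\bphi$-stable surface properly embedded in the open unit ball of $\RR^3$. Then
\[
\sup_{M\cap B_{\RR^3}(0,1/2)}|A|\le C .
\]
The constant $C$ depends only on $\Phi$, and can be chosen uniformly on a $C^4$-neighborhood of $\Phi$.
\end{theo}

In particular, there is $\rho_0=\rho_0(\Phi)>0$ such that every component of $M\cap B_{\RR^3}(0,\rho_0)$ has area at most $2\pi\rho_0^2$. This is an interior area bound of the kind proved in \cite{CL:aniso} for pinched integrands in $\RR^4$.

The area functional is not irreversible, but the method applies to it for a different reason, and answers Question \ref{quest:delta}.

\begin{theo}\label{theo:minimal}
Let $\delta>0$.
\begin{enumerate}[label=(\roman*)]
\item If $M$ is a $\delta$-stable minimal surface properly embedded in the open unit ball of $\RR^3$, then $|A|\le C(\delta)$ on $M\cap B_{\RR^3}(0,1/2)$.
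\item Every connected, complete, embedded, $\delta$-stable minimal surface in $\RR^3$ is a plane.
\end{enumerate}
\end{theo}

\begin{coro}\label{coro:ftc}
A connected, properly embedded minimal surface in $\RR^3$ that is $\delta$-stable outside a compact set, for some $\delta>0$, has finite total curvature.
\end{coro}

\begin{rema}
Theorem \ref{theo:global} is not a complete answer to Question \ref{quest:bern}. It says nothing about immersed surfaces, and we do not know whether its conclusion holds for every $\Phi\in\cE$. In particular, even integrands are never irreversible, and we do not treat even integrands with large ellipticity ratio. The constant in Theorem \ref{theo:local} comes from a compactness argument and is not explicit.
\end{rema}

\subsection{Related work}

For the area functional, the stable Bernstein problem has now been solved in $\RR^4$ through $\RR^7$ \cite{CL:R4,CLMS,Mazet,HLW}. The anisotropic results in higher dimensions \cite{CL:aniso,LiXia} all assume that $\Phi$ is close to area. Restrictions on the integrand also appear in the recent min-max theory with genus bounds of De Rosa--Halavati--Wang \cite{DHW}, when isolated singularities of stable surfaces are removed. See \cite{DeRosa} for a survey.

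Several of our tools are borrowed. Playing area comparison against the test function $1-\rho/R$ is due to Pogorelov \cite{Pog} (see also \cite{CM:param}). That two nearby sheets of an embedded minimal surface produce a positive Jacobi field is a standard principle; cf.\ \cite{MR,MPR:dynamics}. Lemma \ref{lemm:eps} is the usual small total curvature estimate \cite{ChoiSchoen,White:curv}, and the last iteration in Section \ref{sec:curv} is a version of Simon's absorption argument. To our knowledge, the new points are the use of irreversibility in Section \ref{sec:sep} and the inequality \eqref{eq:iterate}, which needs no lower bound on $\delta$.

\subsection{Notation}
\begin{itemize}
\item All surfaces are smooth and without boundary, and $B=B_{\RR^3}(0,1)$ is the open unit ball.
\item $d$ is the intrinsic distance on $M$, and $B_M(x,t)$ is an intrinsic ball. For $Z\subset M$, we set $N_t(Z)=\{x\in M: d(x,Z)<t\}$.
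\item $S$ is the shape operator, $A$ the second fundamental form and $K$ the Gauss curvature.
\item For $Y\subset M$, $|Y|$ is the area of $Y$ and $\kappa(Y)=\int_Y|A|^2$.
\item $\cE_\Lambda$ is the set of $\Phi\in\cE$ with $\|\Phi\|_{C^4(S^2)}\le\Lambda$ and $D^2\Phi(\nu)\ge\Lambda^{-1}$ on $\nu^\perp$ for all $\nu\in S^2$.
\end{itemize}

\subsection{Organization of the paper}
Section \ref{sec:min} explains the strategy and carries it out for the area functional, using results proved later for general integrands. Section \ref{sec:prelim} collects preliminary facts. In Section \ref{sec:sep} we show that, near an irreversible integrand, curved sheets of an embedded surface cannot accumulate. Section \ref{sec:curv} contains the absorption argument and the proofs of Theorems \ref{theo:global} and \ref{theo:local}. Appendix \ref{app:irr} shows that irreversible integrands are dense.

\section{$\delta$-stable embedded minimal surfaces in $\RR^3$}\label{sec:min}

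The idea is to divide the curvature of $M$ into two parts. The first is concentrated at very small scales. By \eqref{eq:delta} and a logarithmic cutoff, it is a small fraction of the total, however small $\delta$ may be. The second part lives on graphical sheets of a definite size. Only boundedly many of these can stay apart from one another in $B$, and a sheet lying very close to another one satisfies an inequality much stronger than \eqref{eq:delta}.

We now make the last statement precise. Let $M$ be properly embedded in $B$ and let $s\in(0,1)$. A point $x\in M$ is \emph{$s$-regular} if $|x|<1-s$ and $|A|\le 1/s$ on $B_M(x,s)$. We say that $M$ satisfies the \emph{sheet inequality with constants $(\eta,C_0)$} if
\begin{equation}\label{eq:sheet}
\int_M|A|^2\varphi^2\le 2\int_M|\nabla\varphi|^2+\frac{\eta}{s^2}\int_M\varphi^2+\frac{C_0}{s^3}
\end{equation}
for every $s\in(0,1)$ and every Lipschitz $\varphi:M\to[0,1]$ whose support is a compact set of $s$-regular points. The following result is proved in Section \ref{sec:curv}.

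\begin{prop}\label{prop:absorb}
For all $\Lambda,\delta>0$ there is $\eta=\eta(\Lambda,\delta)>0$ with the following property. Let $\Phi\in\cE_\Lambda$, and let $M$ be a $\bphi$-stationary, $\delta$-stable surface properly embedded in $B$ with $\kappa(M)<\infty$. If $M$ satisfies the sheet inequality with constants $(\eta,C_0)$, then
\[
|A|\le C(\Lambda,\delta,C_0)\quad\text{on }M\cap B_{\RR^3}(0,1/2).
\]
\end{prop}

For minimal surfaces, the sheet inequality is a consequence of embeddedness alone.

\begin{prop}\label{prop:sheet-min}
For every $\eta>0$ there is $C_0$ such that every minimal surface properly embedded in $B$ satisfies the sheet inequality with constants $(\eta,C_0)$.
\end{prop}

\begin{proof}
Rescale so that $s=1$. Then $M$ is properly embedded in a ball of radius $1/s$, and Lemma \ref{lemm:graph} applies at each point of $\supp\varphi$. Let $\lambda>0$ be small. The constants $C$ below are absolute.

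We measure the distance to the next sheet by
\[
u(x)=\min\Big\{\lambda^3,\ \inf\big\{|h|+\lambda\, d(x,x')^2:\ x'\in M,\ h\ne0,\ x'+h\nu(x')\in M\big\}\Big\},
\]
for $x$ near $\supp\varphi$. Only pairs with $d(x,x')\le\lambda$ and $|h|\le\lambda^3$ matter. Since $M$ is properly embedded, the admissible pairs in this range form a compact set, on which $h$ stays away from $0$. Hence $u>0$, and the infimum is attained where $u<\lambda^3$. As an infimum of functions with uniformly bounded Hessians, $u$ is locally semiconcave. So is $v=\sqrt u$.

We claim that, in the sense of distributions,
\begin{equation}\label{eq:super}
\Delta v\le\big(C\lambda-\tfrac12|A|^2\,\mathbf 1_{\{u<\lambda^3\}}\big)v .
\end{equation}
By semiconcavity it is enough to check this at points $x$ where $v$ is twice differentiable. If $u(x)=\lambda^3$, then $x$ is a maximum point of $v$ and \eqref{eq:super} holds.

Suppose that $u(x)<\lambda^3$. Let $(x',h)$ attain the infimum and put $\ell=d(x,x')\le\lambda$. After reversing $\nu$ if necessary, $h>0$. Near $x'+h\nu(x')$, the surface $M$ touches the normal graph of $u(x)-\lambda\, d(x,\cdot)^2$ from above. It is therefore locally the normal graph of a smooth function $w>0$ defined near $x'$, and at $x'$ we have
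\[
w=u(x)-\lambda\ell^2,\qquad |\nabla w|=2\lambda\ell,\qquad \nabla^2w\ge-C\lambda .
\]
The minimal surface equation for a normal graph over a surface with $|A|+|\nabla A|\le C$ gives
\[
\big|\Delta w+|A|^2w\big|\le C(w^2+|\nabla w|^2)+C(w+|\nabla w|^2)|\nabla^2w| .
\]
At $x'$ this implies $\Delta w\le C\lambda^3(1+|\nabla^2w|)$. Together with the lower bound for $\nabla^2w$, we get $|\nabla^2w|\le C\lambda$. Since $\lambda\ell^2\le u(x)\le\lambda^3$, the right-hand side of the last display is then at most $C\lambda u(x)$. Using also $\big||A|^2(x')-|A|^2(x)\big|\le C\lambda$, we obtain
\begin{equation}\label{eq:w}
\Delta w(x')\le-|A|^2(x)\,u(x)+C\lambda u(x)+C\lambda\ell^2 .
\end{equation}

For small $\xi\in T_xM$, let $\xi'$ be its parallel transport along the short geodesic from $x$ to $x'$. As $|K|\le1$, Jacobi field comparison gives
$d(\exp_x\xi,\exp_{x'}\xi')^2\le\ell^2(1+C|\xi|^2)$. Thus the smooth function
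\[
\tilde u(\exp_x\xi)=w(\exp_{x'}\xi')+\lambda\ell^2(1+C|\xi|^2)
\]
touches $u$ from above at $x$. At $x$ we have $|\nabla\tilde u|=2\lambda\ell$ and $\Delta\tilde u\le\Delta w(x')+C\lambda\ell^2$. Hence, by \eqref{eq:w},
\[
\frac{\Delta v}{v}\le\frac{\Delta\tilde u}{2u}-\frac{|\nabla\tilde u|^2}{4u^2}
\le-\frac12|A|^2+C\lambda+\frac{\lambda\ell^2}{u}\Big(C-\frac\lambda u\Big).
\]
The last term is nonpositive for small $\lambda$, because $\lambda/u\ge\lambda^{-2}$. This proves \eqref{eq:super}. Testing it with $\varphi^2/v$ gives
\begin{equation}\label{eq:close}
\int_{\{u<\lambda^3\}}|A|^2\varphi^2\le2\int_M|\nabla\varphi|^2+C\lambda\int_M\varphi^2 .
\end{equation}

It remains to bound the area of $Y=\supp\varphi\cap\{u=\lambda^3\}$. We claim that $(x,h)\mapsto x+h\nu(x)$ is injective on $Y\times(-\lambda^3/4,\lambda^3/4)$. Otherwise, by Lemma \ref{lemm:graph}(c), there are $x,y\in Y$ with $|x-y|<\lambda^3/2$ and $y\notin B_M(x,r_0)$. By the same lemma, $y=x'+h\nu(x')$ with $0<|h|<\lambda^3/2$ and $d(x,x')\le C\lambda^3$. Then $u(x)\le\lambda^3/2+C\lambda^7<\lambda^3$, a contradiction.

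This map has Jacobian at least $\frac12$, and its image lies in a ball of radius $1/s$. So $|Y|\le C\lambda^{-3}s^{-3}$. Since $|A|\le1$ on $Y$, we obtain \eqref{eq:sheet} from \eqref{eq:close} by choosing $C\lambda\le\eta$ and scaling back.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:minimal}]
For $\tau\in(0,1)$, the surface $(1-\tau)^{-1}M\cap B$ has finite total curvature. Apply Propositions \ref{prop:absorb} and \ref{prop:sheet-min} to it and let $\tau\to0$. This proves (i).

By scaling, (i) shows that a connected, properly embedded, $\delta$-stable minimal surface in $\RR^3$ is a plane. Now let $M$ be as in (ii). If $M$ has bounded curvature, it is proper by a theorem of Rosenberg \cite{Rosenberg}, and we are done. Otherwise we use the local picture theorem on the scale of curvature \cite{MPR:dynamics}. It states that suitably translated and dilated compact pieces of $M$ converge smoothly on compact sets, with multiplicity one, to a connected, non-flat, properly embedded minimal surface in $\RR^3$. The inequality \eqref{eq:delta} is scale invariant and passes to such a limit. This is a contradiction.
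\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:ftc}]
Apply Theorem \ref{theo:minimal}(i) in the balls $B_{\RR^3}(x,|x|/2)$ with $|x|$ large. We find that $|x||A|(x)$ is bounded on $M$. A complete embedded minimal surface in $\RR^3$ with this property has finite total curvature, by the quadratic curvature decay theorem of \cite{MPR:removable}.
\end{proof}

\section{Preliminaries on anisotropic integrands}\label{sec:prelim}

Throughout this section $\Phi\in\cE_\Lambda$, and $M$ is $\bphi$-stationary.

\subsection{First and second variation}
Write $\Psi(\nu)$ for $D^2\Phi(\nu)$, viewed as a positive definite endomorphism of $\nu^\perp$. Stationarity means that $\tr(\Psi(\nu)S)=0$, and the second variation in the direction $\varphi\nu$ is
\[
\int_M\langle\nabla\varphi,\Psi(\nu)\nabla\varphi\rangle-\tr(\Psi(\nu)S^2)\varphi^2 ;
\]
see \cite[Appendix A]{CL:aniso}. It follows that
\begin{equation}\label{eq:K}
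-\tfrac12|A|^2\le K\le0,
\end{equation}
with $K<0$ wherever $A\neq0$. It also follows that a $\bphi$-stable surface is $\delta$-stable for some $\delta=\delta(\Lambda)>0$.

Suppose that $M$ is the graph $x_3=f(z)$, $z\in\RR^2$, with $\nu$ a positive multiple of $\pm(-Df,1)$. Then $\bphi(M)=\int\Phi(\pm(-Df,1))\,dz$, and stationarity reads
\begin{equation}\label{eq:graph}
\sum_{i,j=1}^2\Phi_{ij}\big(\pm(-Df,1)\big)f_{ij}=0 .
\end{equation}
In general, the two signs give different equations.

\subsection{Local estimates}
We first record the usual description of a piece with bounded curvature.

\begin{lemm}\label{lemm:graph}
There are $r_0>0$ and $C$, depending only on $\Lambda$, such that the following holds. Suppose that $B_M(x,1)$ has compact closure and $|A|\le1$ on it.
\begin{enumerate}[label=(\alph*)]
\item On $B_M(x,\frac12)$ we have $|\nabla A|\le C$, and the injectivity radius is at least $r_0$.
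\item Let $e$ be a unit vector with $|e-\nu(x)|\le r_0$. Then a neighborhood of $x$ in $B_M(x,\frac14)$ is the graph of a function $f$ over the disk of radius $2r_0$ in $e^\perp$ centered at the projection of $x$. On this graph $\nu\cdot e>0$, and $\|Df\|_{C^{2,1/2}}\le C$.
\item The map $(x',h)\mapsto x'+h\nu(x')$ is injective on $B_M(x,r_0)\times(-r_0,r_0)$, with Jacobian at least $\frac12$. Every $y\in\RR^3$ with $|y-x|<r_0/4$ is the image of a pair with $|h|\le|y-x|$ and $d(x,x')\le C|y-x|$.
\end{enumerate}
\end{lemm}

\begin{proof}
Except for the higher derivative bounds, these statements hold for every surface with $|A|\le1$. The higher derivative bounds follow by applying the interior Schauder estimates twice to \eqref{eq:graph}.
\end{proof}

\begin{lemm}\label{lemm:eps}
There is $\eps_0=\eps_0(\Lambda)>0$ such that if $B_M(x,3s)$ has compact closure and $\sup_{B_M(x,s)}|A|>1/s$, then $\kappa(B_M(x,3s))\ge\eps_0$.
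\end{lemm}

\begin{proof}
Let $y$ maximize $(3s-d(x,\cdot))|A|$ on $B_M(x,3s)$, and put $m=|A|(y)$. The maximum exceeds $2$. Hence $B_M(y,1/m)\subset B_M(x,3s)$, and $|A|\le2m$ on $B_M(y,1/m)$. After rescaling by $2m$, Lemma \ref{lemm:graph} shows that $|A|\ge\frac14$ on a ball of definite area about $y$. The claim follows, since $\kappa$ is scale invariant.
\end{proof}

\subsection{Neighborhoods of finite sets}
In the next two lemmas, $Z\subset M$ is finite and $\rho=d(\cdot,Z)$. All the neighborhoods of $Z$ that appear are assumed to have compact closure.

\begin{lemm}\label{lemm:area}
We have
\[
\frac{|N_t(Z)|}{t^2}\le\pi\,\#Z+\frac14\int_{N_t(Z)}\Big(1-\frac\rho t\Big)^2|A|^2 .
\]
\end{lemm}

\begin{proof}
Let $\gamma$ be a unit speed geodesic starting at a point of $Z$, and let $m\le t$ be maximal with $\rho(\gamma(\tau))=\tau$ on $[0,m]$. Along $\gamma$, the area element $J$ of polar coordinates satisfies $J''=|K|J$, $J(0)=0$ and $J'(0)=1$. Therefore
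\[
\int_0^mJ\,d\tau=\frac{m^2}2+\frac12\int_0^m(m-\tau)^2|K|J\,d\tau\le\frac{t^2}2+\frac12\int_0^m(t-\tau)^2|K|J\,d\tau .
\]
Up to a null set, the segments $\gamma((0,m))$ cover $N_t(Z)$ exactly once. Integrate over the initial directions, sum over $Z$, and use \eqref{eq:K}.
\end{proof}

\begin{lemm}\label{lemm:log}
Suppose that $M$ is $\delta$-stable and $|N_t(Z)|\le\Theta t^2$ for $t_1\le t\le t_2$, where $L=\log(t_2/t_1)\ge1$. Then $\kappa(N_{t_1}(Z))\le3\Theta/(\delta L)$.
\end{lemm}

\begin{proof}
In \eqref{eq:delta}, take $\varphi=L^{-1}\log(t_2/\rho)$, truncated to have values in $[0,1]$. Integration by parts gives $\int_{\{t_1<\rho<t_2\}}\rho^{-2}\le\Theta+2\Theta L$.
\end{proof}

\section{Separation of curved sheets}\label{sec:sep}

A connected surface properly embedded in a ball divides the ball into two components. Its normal points out of one of them, which we call $E$. So between two sheets with the same orientation there is always a piece of the surface with the opposite orientation. If the two sheets come together, their limit inherits the equation of that piece, even though we have no curvature bound for the piece itself.

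\begin{lemm}\label{lemm:sep}
Let $\Phi_0$ be irreversible and let $\eta>0$. There are $c>0$ and a $C^4$-neighborhood $\cU$ of $\Phi_0$ with the following property. Let $\Phi\in\cU$, and let $M$ be a connected $\bphi$-stationary surface properly embedded in $B$. If $x,y\in M$ are $s$-regular and
\[
|A|^2(x)\ge\eta s^{-2},\qquad|x-y|\le cs,\qquad|\nu(x)-\nu(y)|\le c,
\]
then $d(x,y)<s/2$.
\end{lemm}

\begin{proof}
If not, there are counterexamples $\Phi_k,M_k,x_k,y_k,s_k$ with $\Phi_k\to\Phi_0$ in $C^4$ and $c=c_k\to0$. Translate and rescale so that $x_k=0$ and $s_k=1$. Pass to a subsequence and choose coordinates so that $\nu(x_k)\to e_3$.

By Lemma \ref{lemm:graph}, the pieces of $M_k$ through $x_k$ and $y_k$ are graphs over a fixed disk $D\subset\RR^2$ centered at $0$. They have upward normals and uniform $C^{3,1/2}$ bounds. If the two graphs met, they would coincide, because $M_k$ is embedded; this is excluded by $d(x_k,y_k)\ge\frac12$. So we may call them $f_k<g_k$.

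Both functions solve \eqref{eq:graph} for $\Phi_k$ with the plus sign. Thus $g_k-f_k>0$ solves a uniformly elliptic linear equation with bounded coefficients, and $g_k(0)-f_k(0)\to0$. By the Harnack inequality, after passing to a subsequence, $f_k$ and $g_k$ converge in $C^2_{\mathrm{loc}}(D)$ to the same function $f$. It solves \eqref{eq:graph} for $\Phi_0$ with the plus sign, and $D^2f(0)\neq0$. We will show that $f$ also solves the equation with the minus sign. This contradicts irreversibility.

Let $E_k$ be the side of $M_k$ out of which $\nu$ points, and set
\[
T_k=M_k\cap\{(z,x_3):z\in D,\ f_k(z)<x_3<g_k(z)\}.
\]
Points just above the graph of $f_k$ lie outside $E_k$, while points just below the graph of $g_k$ lie in $E_k$. Hence $T_k$ meets every vertical line over $D$. It is closed in $D\times\RR$, since $M_k$ coincides with each of the two graphs in a neighborhood of that graph.

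Fix $z_0\in D$ and a closed disk $D'\subset D$ centered at $z_0$. Put $\psi(z)=f(z)-|z-z_0|^4$, and let $P_k=(z_k,t_k)$ minimize $x_3-\psi(z)$ on $T_k\cap(D'\times\RR)$. On this set $x_3-\psi=|z-z_0|^4+o(1)$, so $z_k\to z_0$. Near $P_k$, the surface $M_k$ touches a vertical translate of the graph of $\psi$ from above. So it is locally a graph $q_k$ with
\[
Dq_k(z_k)=D\psi(z_k),\qquad D^2q_k(z_k)\ge D^2\psi(z_k).
\]
Moreover, $P_k$ is the lowest point of $T_k$ over $z_k$. The open vertical segment from the graph of $f_k$ to $P_k$ therefore lies outside $E_k$, and $\nu(P_k)$ points downward. Thus $q_k$ solves \eqref{eq:graph} with the minus sign. By ellipticity, and letting $k\to\infty$,
\[
\sum_{i,j=1}^2(\Phi_0)_{ij}\big(Df(z_0),-1\big)f_{ij}(z_0)\le0 .
\]

For the opposite inequality, maximize $x_3-f(z)-|z-z_0|^4$ on the same set. The maximum point is the highest point of $T_k$ on its vertical line. The segment above it, up to the graph of $g_k$, lies in $E_k$, so the normal again points downward. The same argument now gives the reverse inequality. This completes the proof.
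\end{proof}

\begin{prop}\label{prop:sheet-irr}
Let $\Phi_0$ be irreversible and let $\eta>0$. There are $C_0$ and a $C^4$-neighborhood $\cU$ of $\Phi_0$ such that, for $\Phi\in\cU$, every connected $\bphi$-stationary surface properly embedded in $B$ satisfies the sheet inequality with constants $(\eta,C_0)$.
\end{prop}

\begin{proof}
Take $c$ and $\cU$ from Lemma \ref{lemm:sep}. Let $Y$ be the set of $s$-regular points at which $|A|^2\ge\eta s^{-2}$. Cover $B\times S^2$ by at most $Cc^{-5}s^{-3}$ products of a set of diameter at most $cs$ with a set of diameter at most $c$.

By Lemma \ref{lemm:sep}, the points $x\in Y$ for which $(x,\nu(x))$ lies in a given product are contained in one ball $B_M(x_0,s/2)$ with $x_0\in Y$. On this ball $|A|\le1/s$, so it has area at most $Cs^2$ and $\kappa(B_M(x_0,s/2))\le C$. Hence $\kappa(Y)\le Cc^{-5}s^{-3}$. On $\supp\varphi\setminus Y$ we have $|A|^2<\eta s^{-2}$. This gives \eqref{eq:sheet}, even without the gradient term.
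\end{proof}

\section{Curvature estimates}\label{sec:curv}

\begin{proof}[Proof of Proposition \ref{prop:absorb}]
Let $\sigma\in(0,10^{-3})$ be a constant to be fixed below, and put $\eta=2\sigma^2$. It is important that the constants $C,C_1,C_2$ in this proof depend only on $\Lambda$ and $\delta$, and not on $\sigma$.

For $a\in(0,\frac12]$, set
\[
s=\sigma a,\qquad R=a/4,\qquad X_a=\{x\in M:\ |x|<1-a,\ x\text{ is not }s\text{-regular}\}.
\]
Choose a maximal set $Z_a\subset X_a$ whose points are at mutual distance at least $6s$. It is finite, and $X_a\subset N_{6s}(Z_a)$. We will compare
\[
F(a)=\kappa\big(N_{12s}(Z_a)\big)\qquad\text{and}\qquad V(a)=\frac{|N_R(Z_a)|}{R^2};
\]
both vanish if $X_a$ is empty. The balls $B_M(z,3s)$, $z\in Z_a$, are disjoint. So Lemmas \ref{lemm:eps} and \ref{lemm:area} give
\begin{equation}\label{eq:count}
\#Z_a\le F(a)/\eps_0,\qquad |N_{12s}(Z_a)|\le Cs^2F(a).
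\end{equation}

We first show that $F(a)$ is a small fraction of $V(a)$. Use \eqref{eq:delta} with a function that equals $1$ on $N_{R/2}(Z_a)$, vanishes outside $N_R(Z_a)$, and has gradient at most $2/R$. This yields
\begin{equation}\label{eq:kappa}
F(a)\le\kappa\big(N_{R/2}(Z_a)\big)\le4V(a)/\delta .
\end{equation}
By \eqref{eq:count}, \eqref{eq:kappa} and Lemma \ref{lemm:area}, we have $|N_t(Z_a)|\le CV(a)t^2$ for all $t\le R/2$. Lemma \ref{lemm:log}, with $t_1=12s$ and $t_2=R/2$, now gives
\begin{equation}\label{eq:small}
F(a)\le\frac{C_1}{L}V(a),\qquad L=\log\frac1{96\sigma}.
\end{equation}

Next we bound $V(a)$ in terms of $F$. Let $\varphi=(1-d(\cdot,Z_a)/R)_+$. Then
\begin{equation}\label{eq:phi}
\int_M|\nabla\varphi|^2=V(a),\qquad\int_M\varphi^2\le R^2V(a),\qquad V(a)\le\pi\,\#Z_a+\frac14\int_M|A|^2\varphi^2,
\end{equation}
where the last inequality is Lemma \ref{lemm:area}.

To apply the sheet inequality we must cut out the irregular points. We use those belonging to the parameter $a/2$, whose scale is $s'=s/2$. Choose $\chi:M\to[0,1]$ with
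\[
\chi=0\text{ on }N_{7s'}(Z_{a/2}),\qquad\chi=1\text{ outside }N_{12s'}(Z_{a/2}),\qquad|\nabla\chi|\le1/s'.
\]
By \eqref{eq:count}, $\int_M|\nabla\chi|^2\le CF(a/2)$. The support of $\varphi\chi$ lies in $\{|x|\le1-\frac34a\}$ and misses $X_{a/2}$. It is therefore a compact set of $s'$-regular points. We have
\[
|\nabla(\varphi\chi)|^2\le\tfrac54|\nabla\varphi|^2+5|\nabla\chi|^2,\qquad\eta R^2/(s')^2=\tfrac12 .
\]
Hence \eqref{eq:sheet} and \eqref{eq:phi} give
\begin{align*}
\int_M|A|^2\varphi^2&\le F(a/2)+\int_M|A|^2(\varphi\chi)^2\\
&\le\tfrac52V(a)+\tfrac12V(a)+CF(a/2)+8C_0(\sigma a)^{-3}.
\end{align*}
Insert this in the last inequality of \eqref{eq:phi}. The term $\frac34V(a)$ can be absorbed on the left, and with \eqref{eq:count} we obtain
\begin{equation}\label{eq:V}
V(a)\le C_2\big(F(a)+F(a/2)\big)+8C_0(\sigma a)^{-3}.
\end{equation}

Now fix $\sigma=\sigma(\Lambda,\delta)$ so small that $C_1C_2/L\le\frac1{17}$. This also fixes $\eta$. From here on, $C'$ denotes constants that depend only on $\Lambda,\delta,C_0$. Combining \eqref{eq:small} and \eqref{eq:V}, we find
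\begin{equation}\label{eq:iterate}
F(a)\le\tfrac1{16}F(a/2)+C'a^{-3}\qquad\text{for all }a\in(0,\tfrac12].
\end{equation}
Iterating $k$ times,
\[
F(a)\le16^{-k}F(2^{-k}a)+C'a^{-3}\sum_{j=0}^{k-1}\Big(\frac8{16}\Big)^j .
\]
Since $F\le\kappa(M)<\infty$, we may let $k\to\infty$ to get $F(a)\le2C'a^{-3}$. By \eqref{eq:V}, it follows that $V(\frac12)\le C'$.

Finally, take $a=\frac12$ and let $x\in M$ with $|x|<\frac12$. If $x$ is $s$-regular, then $|A|(x)\le2/\sigma$. Otherwise $x\in N_{6s}(Z_a)$, so $B_M(x,R/4)\subset N_{R/2}(Z_a)$. By \eqref{eq:kappa}, $\kappa(B_M(x,R/4))\le C'$. Lemma \ref{lemm:area} with $Z=\{x\}$ gives $|B_M(x,t)|\le C't^2$ for $t\le R/4$. By Lemma \ref{lemm:log}, there is $t_0=t_0(\Lambda,\delta,C_0)>0$ with $\kappa(B_M(x,3t_0))<\eps_0$. Lemma \ref{lemm:eps} then shows that $|A|(x)\le1/t_0$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorems \ref{theo:global} and \ref{theo:local}]
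Let $\Phi_0$ be irreversible. Choose $\Lambda$ so that $\cE_\Lambda$ contains a $C^4$-neighborhood of $\Phi_0$. Let $\delta=\delta(\Lambda)$ be as in Section \ref{sec:prelim}, and let $\eta=\eta(\Lambda,\delta)$ be as in Proposition \ref{prop:absorb}. For this $\eta$, Proposition \ref{prop:sheet-irr} provides $C_0$ and an open $C^4$-neighborhood $\cU_{\Phi_0}\subset\cE_\Lambda$ of $\Phi_0$.

Define $\cG$ to be the union of the sets $\cU_{\Phi_0}$ over all irreversible $\Phi_0$. It is open in $C^4$. By Lemma \ref{lemm:dense}, it is dense in $C^\infty$.

Let $\Phi\in\cU_{\Phi_0}$, and let $M$ be $\bphi$-stable and properly embedded in $B$. For $\tau\in(0,1)$, each component of $(1-\tau)^{-1}M\cap B$ is properly embedded in $B$, is $\delta$-stable, and has finite total curvature. It satisfies the sheet inequality with constants $(\eta,C_0)$, so Proposition \ref{prop:absorb} applies to it. Letting $\tau\to0$ proves Theorem \ref{theo:local}.

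If $M$ is properly embedded in $\RR^3$, apply Theorem \ref{theo:local} to $r^{-1}M\cap B$. We get $|A|\le C/r$ on $M\cap B_{\RR^3}(0,r/2)$. Letting $r\to\infty$ proves Theorem \ref{theo:global}.
\end{proof}

\appendix

\section{Irreversible integrands}\label{app:irr}

For $\Phi\in\cE$ and $p\in\RR^2$, set $\phi^\pm(p)=\Phi(\pm(-p,1))$. Both functions have positive definite Hessians. Define a symmetric matrix $b=b(p)$ by the cross product
\[
(b_{11},b_{12},b_{22})=(\phi^+_{22},-2\phi^+_{12},\phi^+_{11})\times(\phi^-_{22},-2\phi^-_{12},\phi^-_{11}).
\]
Where $b\neq0$, it spans the space of symmetric matrices $W$ that satisfy both equations
\begin{equation}\label{eq:two}
\phi^\pm_{22}W_{11}-2\phi^\pm_{12}W_{12}+\phi^\pm_{11}W_{22}=0 .
\end{equation}
At such points $\det b<0$, because $D^2\phi^+>0$. So there is a unique $1$-form $\beta=\beta_1dp_1+\beta_2dp_2$ on $\{b\ne0\}$ with
\[
b_{12}\beta_1-b_{11}\beta_2=\partial_2b_{11}-\partial_1b_{12},\qquad
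b_{22}\beta_1-b_{12}\beta_2=\partial_2b_{12}-\partial_1b_{22}.
\]
For a nowhere vanishing function $m$, the matrix $mb$ is locally a Hessian if and only if $d\log|m|=\beta$. We define
\[
\cO_\Phi=(\det b)^2(\partial_1\beta_2-\partial_2\beta_1).
\]
By Cramer's rule, $\cO_\Phi(p)$ is a universal polynomial $P$ in the $4$-jets of $\phi^+$ and $\phi^-$ at $p$, and this polynomial vanishes where $b=0$. We use it to define $\cO_\Phi$ on all of $\RR^2$.

\begin{lemm}\label{lemm:dense}
If $\cO_\Phi\ne0$ on a dense subset of $\RR^2$, then $\Phi$ is irreversible. The real analytic integrands with this property are dense in $\cE$ in the $C^\infty$ topology.
\end{lemm}

\begin{proof}
Suppose that a reversible surface has $A\ne0$ at some point. There $K<0$, so the Gauss map is a local diffeomorphism. Moving to a nearby point, we may assume that the surface is locally a graph $f$ with $D^2f$ invertible and $\cO_\Phi(Df)\neq0$. Let $f^*$ be the local Legendre transform of $f$, so that $D^2f^*(Df)=(D^2f)^{-1}$. The two equations \eqref{eq:graph} say that $W=D^2f^*$ satisfies \eqref{eq:two}. Since $b\ne0$, we have $D^2f^*=mb$ with $m$ nowhere zero. Thus $\beta=d\log|m|$ is closed, which contradicts $\cO_\Phi\ne0$. This proves the first assertion.

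Next we check that $P$ is not the zero polynomial. Write $\zeta=p_1+ip_2$ and take, near $0$,
\[
\phi^+=\tfrac12|p|^2,\qquad\phi^-=\phi^++\eps g,\qquad g=\operatorname{Re}\big(\zeta^2+\tfrac i3\zeta^3\bar\zeta\big),
\]
with $\eps>0$ small. Then $g_{\zeta\zeta}=1+i|\zeta|^2$, and $b(0)\ne0$. If $P$ were zero, $\beta$ would be closed near $0$. There would then be a function $w$ whose Hessian is nonzero and solves \eqref{eq:two}. For this choice of $\phi^\pm$, the equations \eqref{eq:two} are equivalent to
\[
\Delta w=0,\qquad\operatorname{Re}\big(w_{\zeta\zeta}\,\overline{g_{\zeta\zeta}}\big)=0 .
\]
So $w_{\zeta\zeta}$ is holomorphic and nonzero, and its argument differs by a constant from $\arg g_{\zeta\zeta}=\arctan|\zeta|^2$. The latter function is not harmonic, a contradiction.

The $4$-jets of $\phi^+$ and $\phi^-$ at $0$ can be varied freely and independently, by perturbing $\Phi$ near $e_3$ and near $-e_3$. Since $P\not\equiv0$, the set $\{\Phi\in\cE:\cO_\Phi(0)\ne0\}$ is open and dense in the $C^\infty$ topology. Its real analytic elements are therefore dense in $\cE$. For each of them, $\cO_\Phi$ is a real analytic function on $\RR^2$ that is not identically zero, so it is nonzero on a dense set.
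\end{proof}

\end{document}
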